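\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\TK}{TK_t}

\title{Clique subdivisions in graphs of large chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for large $k$, every graph of chromatic number $k$ contains a subdivision of a clique of order $\Omega\big(\sqrt{k\log k}/(\log\log k)^2\big)$. This proves a conjecture of Fox, Lee and Sudakov up to the factor $(\log\log k)^2$, and improves the bound $\Omega(\sqrt k)$ of Bollob\'as--Thomason and Koml\'os--Szemer\'edi.
\end{abstract}

\maketitle

\section{Introduction}

An old problem in graph colouring asks how large a clique subdivision is forced by the chromatic number. Let $\sigma(G)$ be the largest $t$ such that $G$ contains a subdivision of $K_t$. Haj\'os conjectured that $\sigma(G)\ge\chi(G)$. Catlin~\cite{Cat} disproved this, and Erd\H{o}s and Fajtlowicz~\cite{EF} showed that almost every graph is a counterexample. Indeed, the random graph $G(n,1/2)$ has $\chi=\Theta(n/\log n)$ and $\sigma=O(\sqrt n)$. So there are graphs with chromatic number $k$ and $\sigma=O(\sqrt{k\log k})$.

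In the other direction, Bollob\'as and Thomason~\cite{BT} and Koml\'os and Szemer\'edi~\cite{KS} proved that average degree $k$ forces $\sigma=\Omega(\sqrt k)$, and hence so does chromatic number $k$. Complete bipartite graphs show that nothing better follows from the degree alone. Stronger bounds are known under extra hypotheses, such as large girth~\cite{KO}, the absence of $4$-cycles~\cite{LM}, or the absence of small dense subgraphs~\cite{IKKL}.

Fox, Lee and Sudakov~\cite{FLS} proved that every $n$-vertex graph has $\chi/\sigma=O(\sqrt n/\log n)$. They conjectured that random graphs are also extremal when the order is unrestricted, that is, that $\chi(G)=k$ implies $\sigma(G)=\Omega(\sqrt{k\log k})$. Their theorem gives this for graphs on $O(k\log k)$ vertices, but it does not improve on $\sqrt k$ once $n\ge k\log^2k$. To our knowledge, no bound growing faster than $\sqrt k$ was known for general graphs.

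We prove the conjecture up to a power of $\log\log k$.

\begin{theorem}\label{thm:main}
For all sufficiently large $t$, every graph with no subdivision of $K_t$ has chromatic number at most
\[
\frac{t^2(\log\log t)^4}{\log t}.
\]
Consequently, for large $k$, every graph $G$ with $\chi(G)=k$ has $\sigma(G)\ge\big\lfloor\sqrt{k\log k}/(2(\log\log k)^2)\big\rfloor$.
\end{theorem}

\noindent Thus the largest chromatic number of a graph with no subdivision of $K_t$ is $t^2/(\log t)^{1+o(1)}$. We do not prove the conjecture in its exact form. The exponent $4$ could be lowered a little, but our argument does not remove the $\log\log t$ factors.

The plan of the proof comes from the work of Gir\~ao and Hunter~\cite{GH} on induced subdivisions in graphs of high girth. They first dispose of the vertices of very large degree by an argument about unbalanced bipartite graphs. They then cut the remaining graph into local pieces, remove the interference between pieces by random sampling and the local lemma, and link branch vertices inside a highly connected subgraph with small boundary.

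We have no girth condition, so we use expanders with small boundary as the pieces. An expander with much more than $t^2$ vertices contains a subdivision of $K_t$, so the pieces are small. Small dense pieces have many independent sets of size close to $\log t$, and contracting these sets gives the saving. Reductions to small graphs were used for Hadwiger's conjecture by Delcourt and Postle~\cite{DP}, by a different method.

\section{Preliminaries}

Logarithms are natural. Throughout, $t$ is sufficiently large, $\TK$ denotes a subdivision of $K_t$, and
\[
\ell=\log t,\qquad m=\log\log t,\qquad d_a=t^2/\ell^{a},\qquad d=d_3 .
\]
When a statement involves a fixed constant $a$, the threshold for $t$ and the implied constants may depend on $a$. We omit rounding where it plays no role. A graph is \emph{$\delta$-sparse} if its edges can be oriented so that every out-degree is at most $\delta$. Every subgraph of such a graph has average degree at most $2\delta$.

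We quote four theorems. The constant in the first is due to Thomas and Wollan~\cite{TW}.

\begin{theorem}[\cite{BT,KS}]\label{thm:BT}
An $n$-vertex graph with no $\TK$ has at most $5t^2n$ edges.
\end{theorem}

\begin{theorem}[Haxell~\cite{Hax}]\label{thm:Hax}
Let $(\mathcal F_i)_{i\in I}$ be finitely many families of sets of size at most $r$. Suppose that, for every non-empty $J\subseteq I$, no set of size at most $2r|J|$ meets all members of $\bigcup_{i\in J}\mathcal F_i$. Then there are pairwise disjoint sets $F_i\in\mathcal F_i$, $i\in I$.
\end{theorem}

\begin{theorem}[Alon, Seymour and Thomas~\cite{AST}]\label{thm:AST}
An $n$-vertex graph with no $K_h$ minor has a set of at most $h^{3/2}\sqrt n$ vertices whose deletion leaves no component with more than $n/2$ vertices.
\end{theorem}

A \emph{separation} of a graph is a pair $(A,B)$ of sets covering its vertices, with no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$.

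\begin{theorem}[Robertson and Seymour~{\cite[Section 5]{RS}}]\label{thm:RS}
Let $Z$ be a set of $2p$ vertices in a graph, and fix a clique minor with at least $3p$ branch sets. Suppose there is no separation $(A,B)$ of order less than $2p$ such that $Z\subseteq A$ and some branch set is disjoint from $A$. Then, for every partition of $Z$ into pairs, there are $p$ disjoint paths joining the pairs.
\end{theorem}

We use the Chernoff bounds and the following form of the local lemma; see~\cite{AS}.

\begin{lemma}\label{lem:LLL}
Consider finitely many events of probability at most $p$, each determined by some members of a family of independent random variables. If each event shares a variable with at most $D$ others and $ep(D+1)\le1$, then with positive probability none of the events occurs.
\end{lemma}

Finally, we need a standard application of dependent random choice.

\begin{lemma}\label{lem:DRC}
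Fix $a\ge1$. Let $A$ and $Y$ be non-empty vertex sets in a graph, with $t^{3/2}\le|A|\le t^3$. Suppose that the vertices of $A$ have on average at least $|Y|/\ell^a$ neighbours in $Y$. Then there are at least $t^{4/3}$ vertices in $A$ such that any two of them have at least $|Y|/\ell^{120a}$ common neighbours in $Y$.
\end{lemma}

\begin{proof}
Choose $r=\lfloor \ell/(10am)\rfloor$ vertices of $Y$ uniformly and independently, and let $A'$ be the set of their common neighbours in $A$. By convexity, $\mathbb E|A'|\ge\ell^{-ar}|A|\ge t^{7/5}$. The expected number of pairs in $A'$ with fewer than $|Y|/\ell^{120a}$ common neighbours in $Y$ is at most $t^6\ell^{-120ar}\le1$. Delete one vertex from each such pair. The expected number of remaining vertices is at least $t^{7/5}-1\ge t^{4/3}$.
\end{proof}

\section{Auxiliary lemmas}

Our first lemma supplies the independent sets. Its proof follows an idea of Fox, Lee and Sudakov~\cite{FLS}. Put
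\[
s=\lfloor \ell/m^{4/3}\rfloor .
\]

\begin{lemma}\label{lem:indep}
Fix $a\ge1$. Let $G$ have no $\TK$, and let $H$ be a subgraph of $G$ with at most $t^2\ell^a$ vertices and minimum degree at least $d_a$. Then every set $A\subseteq V(H)$ of size at least $t^{3/2}$ contains $s$ vertices that are independent in $G$.
\end{lemma}

\begin{proof}
Let $\eta=\ell^{-241a}$. Apply Lemma~\ref{lem:DRC} with $Y=V(H)$ and with $2a$ in place of $a$. This gives $A_0\subseteq A$ of size at least $t^{4/3}$ in which any two vertices have at least $\eta t^2$ common neighbours.

Given $A_i$, suppose some $v_i\in A_i$ is non-adjacent in $G$ to more than $\eta|A_i|$ other vertices of $A_i$. Then let $A_{i+1}$ be the set of these vertices. If this can be done $s$ times, then $v_0,\dots,v_{s-1}$ are independent and we are done.

Otherwise the process stops at a set $A_i$ with $|A_i|\ge\eta^st^{4/3}\ge t$. A random $t$-subset of $A_i$ spans at most $\eta t^2/2$ non-edges on average, so we may fix one that spans at most this many. Since $\eta t^2>\eta t^2/2+t$, we can join its non-adjacent pairs through distinct common neighbours outside it. This gives a $\TK$, a contradiction.
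\end{proof}

Next we introduce the pieces. They are a version of the expanders of Koml\'os and Szemer\'edi~\cite{KS} that is robust under edge deletion, as in~\cite{BM}. Fix $a\ge1$, let $1\le Q\le\ell^a$, and put
\[
\eps(x)=\frac1{10Q\log^2(3+x/t^2)} .
\]
The function $\eps(x)$ is decreasing and $x\eps(x)$ is increasing. An $n$-vertex graph $H$ is an \emph{expander} if, for all $S,W\subseteq V(H)$ with $1\le|S|\le n/2$ and $|W|\le\eps(|S|)|S|$, more than $\eps(|S|)d_a|S|$ edges join $S$ to $V(H)\setminus(S\cup W)$.

\begin{lemma}\label{lem:expander}
Every expander $H$ on $n\ge Q^4m^{4/3}t^2$ vertices contains a $\TK$.
\end{lemma}

\begin{proof}
Let $n_0=\min\{n,t^{30}\}$, $M=n_0/t^2$ and $\eps=\eps(n_0)$. For a large absolute constant $C$, put
\[
L=\Big\lceil\frac C\eps\log\frac{n_0}{\eps d_a}\Big\rceil,\qquad r=\Big\lceil\frac{50tL}{\eps}\Big\rceil .
\]
Since $M\ge Q^4m^{4/3}$, we have $Q^3m\le M^{3/4}$, and therefore
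\[
L/\eps^2=O\big(Q^3(m+\log M)\log^6M\big)=o(M).
\]
Hence $tr=o(\eps n_0)$. Also $r=t\ell^{O(1)}<\eps d_a$.

We first choose $t$ disjoint stars with $r$ leaves each. Suppose fewer have been chosen, and let $W$ be the set of their vertices. Take a set $S$ of $\lfloor n_0/2\rfloor$ vertices outside $W$. Then $|W|\le\eps|S|$, so some vertex of $S$ has more than $\eps d_a>r$ neighbours outside $W$. This gives another star. The centres of the $t$ stars will be the branch vertices.

\medskip\noindent\textbf{Case 1.} $n\le t^{30}$, so that $n_0=n$.

Given $W\subseteq V(H)$, call a vertex $v\notin W$ \emph{trapped} if its ball of radius $L$ in $H-W$ has at most $n/2$ vertices.

\begin{claim}\label{clm:trapped}
If $|W|\le\eps n/8$, then at most $3|W|/\eps$ vertices are trapped.
\end{claim}

\begin{proof}
We record two consequences of expansion. First, a non-empty set $S\subseteq V(H)\setminus W$ with $2|W|/\eps\le|S|\le n/2$ has more than $\eps|S|/2$ neighbours outside $S\cup W$. Otherwise, adding these neighbours to $W$ would violate the definition. Second, at most $|W|/\eps$ vertices of $H-W$ have degree at most $\eps d_a$ in $H-W$. Otherwise, any $\lfloor|W|/\eps\rfloor+1$ of them would violate the definition.

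Suppose the claim fails, and work in $H-W$. There is a set $T$ of more than $2|W|/\eps$ trapped vertices, each of degree greater than $\eps d_a$. Let $Y\subseteq T$ be maximal such that its vertices have pairwise disjoint neighbourhoods. Then $|Y|\le n/(\eps d_a)$. The ball of radius $2$ around $Y$ contains $T$ and has more than $\eps d_a$ vertices. Each further step multiplies the size of the ball by at least $1+\eps/2$ until it exceeds $n/2$. This takes $O(\eps^{-1}\log(n/(\eps d_a)))$ steps.

Now split $Y$ into two halves. The ball of the same radius around one of them has more than $n/4\ge2|W|/\eps$ vertices, and after $O(1/\eps)$ more steps it exceeds $n/2$. After $\lceil\log_2|Y|\rceil$ such halvings we are left with a single vertex of $T$. If $C$ is large, its ball of radius $L$ has more than $n/2$ vertices. This is a contradiction.
\end{proof}

For each pair $ij$ of stars, let $\mathcal F_{ij}$ consist of the vertex sets of the paths that join a leaf of star $i$ to a leaf of star $j$, avoid all the centres, and have at most $2L+1$ vertices. Pairwise disjoint members of these families give a $\TK$. So it suffices to check the condition of Theorem~\ref{thm:Hax}.

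Let $J$ be a non-empty set of pairs, and let $W_0$ be a set of at most $2(2L+1)|J|$ vertices. Let $W$ be $W_0$ together with the centres. Then $|W|\le6L|J|+t\le\eps n/8$. Call a star \emph{bad} if each of its leaves is trapped or lies in $W$. By Claim~\ref{clm:trapped}, the number $\beta$ of bad stars satisfies
\[
\beta\le\frac{4|W|}{\eps r}\le\frac{24|J|}{50t}+\frac12 .
\]
As $\beta$ is an integer, it follows that $\beta t<|J|$. Hence some pair $ij\in J$ involves no bad star. Each of the stars $i$ and $j$ has a leaf whose ball of radius $L$ in $H-W$ has more than $n/2$ vertices. These two balls meet, so some member of $\mathcal F_{ij}$ avoids $W_0$, as required.

\medskip\noindent\textbf{Case 2.} $n>t^{30}$.

We claim that $H$ has a $K_{t^3}$ minor. If not, Theorem~\ref{thm:AST} gives a set $W$ of at most $n^{0.65}$ vertices and a union $S$ of components of $H-W$ with $n/5\le|S|\le n/2$. Then $|W|\le\eps(|S|)|S|$, which contradicts expansion. Fix such a minor, and discard the branch sets that contain a centre.

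Form $H'$ from $H$ by replacing each centre with $t-1$ copies, each adjacent to exactly the leaves of its star. Let $Z$ be the set of all $t(t-1)$ copies. Pair them up so that any two centres are represented in exactly one pair. Disjoint paths in $H'$ joining these pairs give a $\TK$ in $H$. By Theorem~\ref{thm:RS}, we may therefore assume that $H'$ has a separation $(A,B)$ of order less than $|Z|$ such that $Z\subseteq A$ and some branch set is disjoint from $A$.

Let $j\ge1$ be the number of centres with a copy in $A\setminus B$. All copies of the other centres lie in $A\cap B$, so $|(A\cap B)\setminus Z|<j(t-1)$. Let $W$ consist of $(A\cap B)\setminus Z$ and the centres, so that $|W|\le2jt$. The sets $A\setminus(B\cup Z)$ and $B\setminus A$ partition $V(H)\setminus W$, and no edge joins them. The first contains at least $j(r-t)\ge|W|/\eps$ leaves. The second contains every branch set that misses $A\cap B$, so it has at least $t^3-t-t^2\ge|W|/\eps$ vertices.

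Let $S$ be the smaller of the two sets. Since $|W|/\eps\le n_0$ and $x\eps(x)$ is increasing, we have $\eps(|S|)|S|\ge|W|$. This contradicts expansion.
\end{proof}

It follows that a graph with no $\TK$ can be cut into small parts at little cost.

\begin{lemma}\label{lem:partition}
Fix $a\ge1$ and let $1\le Q\le\ell^a$. Let $G$ be an $n$-vertex graph with no $\TK$. Then there are a set $X$ of at most $n/Q$ vertices and a partition of $V(G)\setminus X$ such that
\begin{enumerate}
\item every part has at most $Q^4m^{4/3}t^2$ vertices;
\item at most $2d_an$ edges join different parts;
\item every part is a single vertex or induces a connected graph of minimum degree at least $d_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $X=\varnothing$ and the single part $V(G)$. Suppose a part $P$ has more than $t^2$ vertices and $G[P]$ is not an expander, as witnessed by $S$ and $W$. Move $W$ to $X$, replace $P$ by $S\setminus W$ and $P\setminus(S\cup W)$, and charge $\eps(|S|)$ to each vertex of $S$. Repeat this for as long as possible.

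The sizes of the successive sets $S$ containing a given vertex drop by a factor of at least $2$, and all but the last exceed $t^2$. So the total charge on a vertex is at most
\[
\eps(0)+\sum_{i\ge0}\eps(2^it^2)<1/Q.
\]
Hence $|X|\le n/Q$, and at most $d_an$ edges join different parts. Property (1) holds by Lemma~\ref{lem:expander}.

Now, while some part with at least two vertices contains a vertex with fewer than $d_a$ neighbours in it, make that vertex a part by itself. This adds at most $d_an$ edges between parts. Finally, split every part into its components.
\end{proof}

The last lemma of this section removes the large degrees. Its first half is an argument of Ossona de Mendez, Oum and Wood~\cite{OOW}. Its second half plays the role of the lemma on unbalanced bipartite graphs in~\cite{GH}. Put $b=2500$.

\begin{lemma}\label{lem:degree}
If $G$ has no $\TK$, then $G$ is the edge-disjoint union of spanning subgraphs $G_0,G_1,G_2$ such that $G_0$ is $t$-sparse, $G_1$ is $d$-sparse, $\Delta(G_1\cup G_2)\le t^5$ and $\Delta(G_2)\le t^2\ell^b$.
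\end{lemma}

\begin{proof}
Given $\delta$ and $\Delta$, consider the following process on a graph. At each step, either delete a vertex of degree at most $\delta$ and orient its edges away from it, or delete an edge whose ends both have degree at most $\Delta$. If the process deletes everything, then it splits the graph into a $\delta$-sparse graph and a graph of maximum degree at most $\Delta$.

Otherwise the process gets stuck at a subgraph on $n\ge1$ vertices. Let $X$ be the set of its vertices of degree greater than $\Delta$, and let $Y$ be the set of the others. Every vertex of $Y$ has more than $\delta$ neighbours in $X$, and $|X|\le10t^2n/\Delta$ by Theorem~\ref{thm:BT}. We run the process twice and show that it does not get stuck.

\medskip
First run it on $G$ with $\delta=t$ and $\Delta=t^5$, and suppose it gets stuck. Go through the vertices $y\in Y$, and assign to each a pair of its neighbours in $X$ that has not been used before. This is always possible, since otherwise $t$ neighbours of $y$ would be the branch vertices of a $\TK$. The assigned pairs form a graph on $X$ whose $1$-subdivision lies in $G$. By Theorem~\ref{thm:BT}, $|Y|\le5t^2|X|\le50n/t$. This is impossible, as $|Y|\ge n/2$. We obtain $G_0$, and the other edges form a graph of maximum degree at most $t^5$.

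\medskip
Now run the process on this graph with $\delta=d$ and $\Delta=t^2\ell^b$, and suppose it gets stuck. Then $|X|\le20|Y|/\ell^b$. Keep exactly $d$ edges at each vertex of $Y$, and call the resulting bipartite graph $B$. The vertices of $X$ of degree less than $d\ell^b/40$ in $B$ meet at most half of its edges. The other degrees fall into at most $8\ell$ dyadic ranges. So there are $D\ge d\ell^b/40$ and a set $X'\subseteq X$ of vertices with degrees in $[D,2D)$ that meets $E\ge d|Y|/(16\ell)$ edges of $B$.

Call two distinct vertices of $Y$ \emph{partners} if they have at least $t^2/\ell^{20}$ common neighbours in $B$. Every $y\in Y$ has fewer than $t^2\ell^{2400}$ partners. Indeed, otherwise apply Lemma~\ref{lem:DRC} with $a=20$ to $N_B(y)$ and the set of partners of $y$. This gives $t$ vertices, any two of which have at least $t^2$ common neighbours, and hence a $\TK$.

Let $Y'$ contain each vertex of $Y$ independently with probability $q=d/D\le40/\ell^b$. Define a graph $B'$ on $X'\cup Y'$ by keeping an edge $xy$ of $B$, with $x\in X'$ and $y\in Y'$, if
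\begin{itemize}
\item $x$ has at most $4d$ neighbours in $Y'\setminus\{y\}$ in $B$, and
\item $y$ has fewer than $t^2/\ell^{20}$ partners in $Y'$.
\end{itemize}
Given $y\in Y'$, Markov's inequality shows that these conditions fail with probability at most $1/2$ and $40/\ell$ respectively. So $\mathbb E\,e(B')\ge qE/3$. The number $n'$ of vertices of $B'$ satisfies $\mathbb E\,n'\le E/D+q|Y|\le17\ell qE/d$. We may therefore fix an outcome with $e(B')>dn'/(60\ell)$. Note that $\Delta(B')\le5d$.

Apply Lemma~\ref{lem:partition} to $B'$ with $a=5$ and $Q=\ell^2$. At most $8dn'/\ell^2<e(B')$ edges meet the deleted set or join different parts. So some part spans an edge. This part has at most $t^2\ell^9$ vertices and induces minimum degree at least $t^2/\ell^5$.

Take a vertex $y\in Y'$ in this part. At least $t^4/\ell^{10}$ walks of length two in the part start at $y$. At most $d$ of them end at $y$, and at most $dt^2/\ell^{20}$ end at a partner of $y$. At most $t^2\ell^9\cdot t^2/\ell^{20}=t^4/\ell^{11}$ end elsewhere. These three bounds sum to less than $t^4/\ell^{10}$, a contradiction. So the second run also succeeds, and it gives $G_1$ and $G_2$.
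\end{proof}

\section{Main proofs}

\subsection{Key proposition}

Lemma~\ref{lem:partition} covers most of the vertices by small parts. Repeating it on the uncovered vertices would take a number of rounds that grows with the order of the graph. We instead find a polylogarithmic number of sets, each of which splits into small parts, such that every vertex lies in a constant proportion of the sets.

Put $a_0=5b+20$ and $c=5a_0$. A \emph{piece} of a graph is a vertex set that is either a single vertex, or induces a connected graph with at most $t^2\ell^c$ vertices and minimum degree at least $d_c$.

\begin{proposition}\label{prop:key}
Let $G$ have no $\TK$ and maximum degree at most $t^2\ell^b$, and let $N=\lceil\ell^{2c+2}\rceil$. Then there are sets $U_1,\dots,U_N\subseteq V(G)$ with the following properties.
\begin{enumerate}
\item Every vertex lies in at least $N/4$ of them.
\item Each $U_i$ can be partitioned into subsets of pieces, called \emph{clusters}, so that the edges of $G[U_i]$ between different clusters form a $d$-sparse graph.
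\end{enumerate}
\end{proposition}

\begin{proof}
Write $V=V(G)$. A \emph{block} consists of a piece $P$, a set of \emph{marked} vertices in $P$, and an assignment of each edge between a marked vertex and $V\setminus P$ to one of its two ends. A \emph{tiling} is a set of blocks whose pieces partition $V$. Given a tiling, let $\lambda(v)$ be the number of edges assigned to $v$, summed over all its blocks, and put
\[
g(v)=\mathbf 1[v\text{ is marked}]-\lambda(v)/d .
\]

We first treat vertex weights. Splitting the weights into ranges and then applying duality is a device from Dvo\v{r}\'ak's work on fractional fragility~\cite{Dv}.

\begin{claim}\label{clm:weights}
For every $y\colon V\to(0,\infty)$ there is a tiling with $\sum_vy(v)g(v)\ge y(V)/3$.
\end{claim}

\begin{proof}
Let $R=\ell^{b+4}$. Given $j\in\{0,1,2,3\}$, partition $V$ into the sets
\[
V_i=\{v:R^{4i+j}\le y(v)<R^{4i+j+4}\},\qquad i\in\mathbb Z .
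\]
Mark $v\in V_i$ if $R^{4i+j+1}\le y(v)<R^{4i+j+3}$. Each vertex is marked for exactly two values of $j$. So we may fix $j$ such that the marked vertices have weight at least $y(V)/2$.

Apply Lemma~\ref{lem:partition} to each $G[V_i]$ with $a=a_0$ and $Q=\ell^{a_0}$. The parts, together with the deleted vertices as singletons, partition $V$ into pieces. In every block, assign each relevant edge to its lighter end, breaking ties arbitrarily. An edge is assigned by at most two blocks. We bound the total weight of the lighter ends of the assigned edges.

If an assigned edge joins different sets $V_i$, then one of its ends is marked, so the weights of its ends differ by a factor of at least $R$. Such edges contribute at most $t^2\ell^by(V)/R=d\,y(V)/\ell$.

Inside $V_i$, at most $(2+\ell^b)d_{a_0}|V_i|$ edges join different pieces, and every vertex has weight at most $R^4y(V_i)/|V_i|$. These edges contribute at most $3\ell^bd_{a_0}R^4y(V_i)=3d\,y(V_i)/\ell$.

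Altogether $\sum_vy(v)\lambda(v)\le8d\,y(V)/\ell$, and the claim follows.
\end{proof}

There are finitely many tilings. By the minimax theorem, there is therefore a random tiling with $\mathbb E\,g(v)\ge1/3$ for every $v$. Let $x_\beta$ be the probability that it contains the block $\beta$, and discard the blocks with $x_\beta=0$. For each vertex $v$, the values $x_\beta$ of the blocks containing $v$ sum to $1$.

This random tiling may have long-range correlations. We remove them by a rounding scheme in the style of Kleinberg and Tardos~\cite{KT}. Give each block $\beta$ an independent exponential random variable of rate $x_\beta$, called its \emph{time}. Each vertex \emph{chooses} the earliest block that contains it. If $v$ lies in $\beta$, then it chooses $\beta$ with probability exactly $x_\beta$.

Call $v$ \emph{active} if it is marked in the block that it chooses. An active vertex $v$ assigns each edge from $v$ to the outside of this block in the way the block prescribes. Let $\lambda'(u)$ be the total number of assignments to $u$, and put
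\[
g'(u)=\mathbf 1[u\text{ is active}]-\lambda'(u)/d .
\]
By linearity of expectation, $\mathbb E\,g'(u)=\mathbb E\,g(u)\ge1/3$. Let $U=\{u:g'(u)>0\}$. Since $g'\le1$, each vertex lies in $U$ with probability at least $1/3$.

\begin{claim}
The set $U$ always has a partition as in \textup{(2)}.
\end{claim}

\begin{proof}
Put two vertices of $U$ in the same cluster if they choose the same block. Every $u\in U$ is active and has $\lambda'(u)<d$. Let $uv$ be an edge between different clusters, and say that $v$ chooses the earlier block. Then $u$ lies outside that block, since otherwise $u$ would not have chosen a later one. So $v$ assigns the edge to one of its ends. Orient it away from that end. The out-degree of each $u\in U$ is then at most $\lambda'(u)<d$.
\end{proof}

Let $U_1,\dots,U_N$ be independent copies of $U$. The event that a given vertex $u$ lies in fewer than $N/4$ of them has probability at most $e^{-N/72}$. It is determined by the times of the blocks that contain $u$ or a neighbour of $u$. By the minimum degree condition, a piece has diameter at most $3\ell^{2c}$. So the events for two vertices share a variable only if the vertices are at distance at most $3\ell^{2c}+2$. Each event therefore shares a variable with at most $\exp(10\ell^{2c+1})$ others, and Lemma~\ref{lem:LLL} gives an outcome satisfying (1).
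\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ have no $\TK$. Take $G_0,G_1,G_2$ from Lemma~\ref{lem:degree}, and apply Proposition~\ref{prop:key} to $G_2$ to obtain $U_1,\dots,U_N$. Put $K=16m^{4/3}t^2$.

\medskip\noindent\textbf{Step 1. Shrinking the clusters.}
Let $C$ be a cluster, and apply Lemma~\ref{lem:partition} to $G_2[C]$ with $a=4$ and $Q=2$. At most $|C|/2$ vertices are deleted, and at most $2d|C|/\ell$ edges join different parts. Delete also the vertices that meet more than $d$ of these edges; there are at most $|C|/4$ of them. At least $|C|/4$ vertices remain. They lie in parts of size at most $K$, and each has at most $d$ neighbours in the other parts.

Repeat this on the set of deleted vertices. As $|C|\le t^2\ell^c$, after $O(m)$ rounds at most $t^2$ vertices are left. These form a single part in one final round.

For each $i$ and each round, collect the parts produced in that round from all the clusters of $U_i$. Call their union a \emph{layer}. The layers have the following properties.
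\begin{enumerate}
\item[(a)] There are $O(Nm)$ layers, and every vertex lies in at least $N/4$ of them.
\item[(b)] In each layer, the edges of $G_1\cup G_2$ between different parts form a $3d$-sparse graph. We fix an orientation that witnesses this.
\item[(c)] Each part has at most $K$ vertices, and any $t^{3/2}$ of them include $s$ vertices that are independent in $G$.
\end{enumerate}
Property (c) follows from Lemma~\ref{lem:indep}, since each part lies in a piece of $G_2$.

\medskip\noindent\textbf{Step 2. Sampling.}
Independently, let each vertex pick one of the layers containing it uniformly at random. By (a), it picks any given layer with probability at most $4/N$. For each layer we consider two kinds of bad event:
\begin{itemize}
\item more than $8K/N$ vertices of a given part pick this layer;
\item more than $24d/N$ out-neighbours of a given vertex, in the orientation from (b), pick this layer.
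\end{itemize}
By the Chernoff bound, each has probability at most $e^{-t}$. Each is determined by the picks of at most $K$ vertices. Since $\Delta(G_1\cup G_2)\le t^5$, each shares a variable with at most $t^8$ others. By Lemma~\ref{lem:LLL}, we may fix an outcome with no bad event.

\medskip\noindent\textbf{Step 3. Colouring.}
Fix a layer, and keep only the vertices that picked it. By (c), what remains of each part can be split into independent sets of $G$ of size $s$ and fewer than $t^{3/2}$ single vertices. Contract each of these independent sets to a vertex.

In the resulting graph, each part has at most $8K/(Ns)+t^{3/2}$ vertices. The edges between different parts come from $G_0$ or from (b), so they form an $s(t+24d/N)$-sparse graph. Every subgraph therefore has average degree at most
\[
\frac{8K}{Ns}+t^{3/2}+2s\Big(t+\frac{24d}N\Big).
\]
So the graph can be coloured greedily with at most one more colour than this. As the contracted sets are independent, we get a proper colouring of the vertices of $G$ that picked the layer.

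Use disjoint palettes for the $O(Nm)$ layers. Since $N=\ell^{O(1)}$, we obtain
\[
\chi(G)=O\Big(\frac{mK}s+msd\Big)+t^{3/2}\ell^{O(1)}=O\Big(\frac{t^2m^{11/3}}{\ell}\Big).
\]
This is at most $t^2m^4/\ell$ for large $t$, which proves the first statement.

For the second, let $t=\lfloor\sqrt{k\log k}/(2(\log\log k)^2)\rfloor$. For large $k$ we have $\sqrt k\le t\le k$, and so $t^2m^4/\ell\le k/2$. Hence every graph of chromatic number $k$ contains a $\TK$.
\end{proof}

\end{document}
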